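\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}

\begin{document}

\title{Uniform bounds for the free rank of symmetry of products of spheres}
\author{Claude}
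\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that a free action of $(\Z/p)^r$ on a product of $k$ spheres forces $r\leq k$. We prove this when $p$ exceeds a bound depending only on $k$, and for all primes when the dimensions of the spheres exceed a bound depending only on $k$. For products of odd dimensional spheres it suffices that $p$ is larger than the dimension of each factor, however many factors there are. The proofs use a weighted filtration of the group algebra and the Morava $E$-theory of free loop spaces.
\end{abstract}

\maketitle

\section{Introduction}

The {\em free $p$-rank} of a space is the largest $r$ for which $(\Z/p)^r$ acts freely on it. For an odd prime $p$, Smith theory shows that this number is $1$ for odd dimensional spheres and $0$ for even dimensional ones. We study it for a product
\[
   X=S^{n_1}\times\dots\times S^{n_k}\, ,\qquad n_i\geq 1\, .
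\]
Let $k_o$ be the number of odd $n_i$, and let $\delta$ be the number of distinct values among the $n_i$. The central problem is the following, see \cite[Question 7.2]{AB}.

\begin{conj}\label{conj} A free action of $(\Z/p)^r$ on $X$ can exist only for $r\leq k$.
\end{conj}

For odd $p$ one expects the stronger inequality $r\leq k_o$. The conjecture is known in these situations:
\begin{enumerate}[1)]
\item $k\leq 2$, by Heller \cite{He}.
\item $p$ is odd and $n_1=\dots=n_k$, by Carlsson \cite{Ca} and Adem--Browder \cite{AB}.
\item $p>3\dim X$, by Hanke \cite{Ha}, who obtains $r\leq k_o$.
\item The $n_i$ are large in terms of $p$, $k$ and the differences $|n_i-n_j|$, by Okutan--Yal\c c\i n \cite{OY}.
\item $p=2$, by VandeBogert \cite{V}.
\end{enumerate}
For odd $p$ and simplicial actions, joint work of VandeBogert and Walker announced in \cite{V} gives the weaker estimate $r\leq k(p-1)/\log_2p$.

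Our main theorem strengthens 3). It has a version in which the dimensions play no role, and a version in which the number of factors plays no role.

\begin{thm}\label{main} Let $p$ be an odd prime and let $(\Z/p)^r$ act freely on $X$. Then $r\leq k_o$ in each of the following cases:
\begin{enumerate}[1)]
\item $p>2\min\{\dim X,\ k(k+3)^{k/2}\}$.
\item All $n_i$ are odd and $p>\min\{\max_i n_i,\ 2^{\delta}\}$.
\end{enumerate}
\end{thm}

Linear actions attain the bound, so in these cases the free $p$-rank equals $k_o$. For example, part 2) covers all products of odd dimensional spheres with at most two different dimensions at every prime $p\geq5$. Our second result deals with small primes. It removes the restriction on the differences from 4) and makes the bound explicit.

\begin{thm}\label{high} Let $p$ be any prime and let $n_i>4p^k$ for all $i$. If $(\Z/p)^r$ acts freely on $X$, then $r\leq k$.
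\end{thm}

Using Theorem \ref{main} for $p>2k(k+3)^{k/2}$ and Theorem \ref{high} for the other primes, we obtain a statement with no condition on $p$.

\begin{cor} If $n_i>4(2k)^k(k+3)^{k^2/2}$ for all $i$, then Conjecture \ref{conj} holds for $X$ at every prime.
\end{cor}

No assumption is made about the action on homology. The proofs apply equally to free cellular actions on finite dimensional complexes homotopy equivalent to $X$. Theorem \ref{high} follows from a general statement about loop spaces. We write $Y_G$ for the Borel space of a $G$-space $Y$.

\begin{thm}\label{growth} Let $G=(\Z/p)^r$ act on a $(q-1)$-connected space $Y$, where $q>2+2\,\frac{p^r-1}{p-1}$. If $H^*(Y_G;\F_p)$ is finite dimensional, then
\[
   \liminf_{N\to\infty}\ N^{-r}\sum_{j\leq N}\dim H^j(\Omega Y;\F_p)>0\, .
\]
\end{thm}

Some connectivity is needed here. The Lie group $G_2$ contains $(\Z/2)^3$, but for $\Omega G_2$ the sum grows only quadratically.

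The outline of our proof of Theorem \ref{main} goes back to Halperin \cite{Hal} and Hanke \cite{Ha}: each odd dimensional sphere contributes one equation, and Krull's principal ideal theorem bounds the number of unknowns. Hanke obtains the equations from a commutative model of the Borel space, built from the forms of Cenkl and Porter \cite{CP}. This model is valid in a range of degrees depending on $p$, and the range has to contain $\dim X$. We model only the fibre, as an algebra with group action, and test it against a family of shifted cyclic subgroups in the sense of Carlson \cite{Car}. Restriction to such a subgroup is not compatible with tensor products. Section \ref{filt} introduces a filtration of the group algebra which singles out the subgroup and is compatible with them. The equations are then constructed in Section \ref{tame} for part 1) and in Section \ref{odd} for part 2). The treatment of nontrivial actions on homology follows an idea of Adem and Browder \cite{AB}.

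Theorem \ref{growth} is proved in Section \ref{loops} by a different method. We compare two estimates for the image of the Morava $E$-theory of $B(G\times S^1)$ in the equivariant $E$-theory of the free loop space. One of them rests on a general position lemma, proved in the appendix, which is modelled on Goodwillie's nilpotence theorem in cyclic homology \cite{Go}.

We do not prove Conjecture \ref{conj} in full. It remains open for odd primes that are too small for Theorem \ref{main} when some factor has dimension at most $4p^k$. Moreover, in Theorem \ref{high} we obtain the bound $k$ and not $k_o$.

\section{Proof of Theorem \ref{main}}\label{proof}

In Sections \ref{proof}--\ref{odd} the prime $p$ is odd, $\F=\F_p$, cohomology has coefficients in $\F$ unless stated otherwise, and $G=(\Z/p)^r$ acts freely on $X$. Thus $H^n(X_G)=0$ for large $n$, and likewise for subgroups of $G$.

Let $x_i\in H^{n_i}(X)$ be the standard generators. For $I\subset\{1,\dots,k\}$ put $x_I=\prod_{i\in I}x_i$ and $n_I=\sum_{i\in I}n_i$, and use the same notation for sums of other sequences. Let $V\cong\Z^k$ be the module of indecomposables of $H^*(X;\Z)$. Let $G_0\subset G$ be the kernel of the action on $V$, and let $r_0$ be its rank. An element of $G_0$ acts unipotently and with finite order on the lattice $H^*(X;\Z)$. Hence $G_0$ acts trivially on $H^*(X;\Z)$ and on $H^*(X)$.

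\begin{defn} Positive integers $w_1,\dots,w_k$ are {\em weights of the first kind} if for all $i$ and $I$
\[
  n_I<n_i\ \Rightarrow\ w_I<w_i\, ,\qquad\text{and, for even }n_i,\qquad n_I<2n_i\ \Rightarrow\ w_I<2w_i\, .
\]
They are {\em weights of the second kind} if $w_i$ is a strictly increasing function of $n_i$, and $n_j+n_l<n_i$ implies $w_j+w_l\leq w_i$.
\end{defn}

The two parts of the next proposition are proved in Sections \ref{tame} and \ref{odd}.

\begin{prop}\label{later}
\begin{enumerate}[1)]
\item Let $G=G_0$, and let $w_i$ be weights of the first kind with $2\sum w_i<p$. Then for some $k'\geq0$ there are $k_o+k'$ elements of the maximal ideal of $\F[[a_1,\dots,a_r,u_1,\dots,u_{k'}]]$ modulo which all variables are nilpotent.
\item Let all $n_i$ be odd, and let $w_i$ be weights of the second kind with $2w_i<p$ for all $i$. Then there are $\dim(V\otimes\F)_G$ elements of the maximal ideal of $\F[[a_1,\dots,a_{r_0}]]$ modulo which all variables are nilpotent.
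\end{enumerate}
\end{prop}

Here $(V\otimes\F)_G$ denotes the coinvariants.

\begin{lem}\label{weights} There are weights of the first kind with $\sum w_i\leq\min\{\dim X,k(k+3)^{k/2}\}$.
\end{lem}

\begin{proof} One choice is $w_i=n_i$. For the other bound, consider the polyhedron in $\mathbb R^k$ defined by the relevant inequalities $w_i-w_I\geq1$ and $2w_i-w_I\geq1$. It contains $(n_i)$. It lies in the positive orthant, since $I=\emptyset$ is allowed. So it has a vertex $w$, which solves a nonsingular integral system $Bw=(1,\dots,1)$. All entries of a row of $B$ lie in $\{0,\pm1\}$, except for at most one entry $2$. By Cramer's rule $|\det B|\,w$ is an integral point of the polyhedron, and by Hadamard's inequality its coordinates are at most $(k+3)^{k/2}$.
\end{proof}

Write $V\otimes\Q$ as a sum of $\ell_0$ trivial and $\ell_1$ nontrivial irreducible representations. Each nontrivial one has dimension $p-1$ and a kernel of index $p$. Therefore
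\[
   k=\ell_0+(p-1)\ell_1\, ,\qquad r-r_0\leq\ell_1\, .
\]

In case 1) of Theorem \ref{main}, take the weights of Lemma \ref{weights}. Then $k\leq\sum w_i<p/2$, so $\ell_1=0$ and $G=G_0$. Proposition \ref{later} and Krull's theorem \cite[Theorem 10.2]{Ei} give $r+k'\leq k_o+k'$.

In case 2) there are two choices of weights of the second kind. If $p>\max n_i$, take $w_i=(n_i+1)/2$. If $p>2^\delta$, take $w_i=2^{j-1}$, where $n_i$ is the $j$-th smallest of the $\delta$ values. In both cases $2w_i<p$, so Krull's theorem gives $r_0\leq\dim(V\otimes\F)_G$. Now $V\otimes\Z_{(p)}$ is an iterated extension of $\ell_0+\ell_1$ rationally irreducible lattices. Each of them is free of rank one over $\Z_{(p)}$ or over the discrete valuation ring $\Z_{(p)}[e^{2\pi i/p}]$, so its mod $p$ coinvariants are one dimensional. Hence
\[
   r\leq r_0+\ell_1\leq\ell_0+2\ell_1\leq k\, .
\]
This proves Theorem \ref{main}.

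\section{A weighted filtration of the group algebra}\label{filt}

Let $g_1,\dots,g_r$ be a basis of $G$. Let $E_0=\langle g_0\rangle$ be a further group of order $p$, acting trivially on $X$, and put $E=E_0\times G$. Let $\cO$ be a commutative $\F$-algebra with chosen elements $a_1,\dots,a_r$. All constructions in this section commute with base change in $\cO$. Put
\[
  z_i=\sum_{j=1}^{p-1}\frac{(-1)^{j-1}}{j}(g_i-1)^j\, ,\qquad \zeta_0=z_0+\sum_{i=1}^ra_iz_i\, ,\qquad \zeta_i=z_i\quad(i\geq1)\, .
\]
Then $\cO E=\cO[\zeta_0,\dots,\zeta_r]/(\zeta_0^p,\dots,\zeta_r^p)$. Give $\zeta_0$ the weight $p$ and the other $\zeta_i$ the weight $1$. Let $J^w$ be the ideal spanned by the monomials of weight at least $w$.

\begin{lem}\label{hopf} The coproduct of $\cO E$ satisfies $\Delta(J^w)\subset\sum_vJ^v\otimes J^{w-v}$.
\end{lem}

\begin{proof} The truncated logarithm is additive up to terms of degree $p$. Hence $\Delta\zeta_i-\zeta_i\otimes1-1\otimes\zeta_i$ lies in the $p$-th power of the augmentation ideal of $\cO E\otimes\cO E$, and so has weight at least $p$. This proves the claim for the $\zeta_i$, and $\Delta$ is multiplicative.
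\end{proof}

We compute the cohomology of $E$ with the tensor product of the periodic resolutions over the rings $\cO[\zeta_i]/(\zeta_i^p)$, whose differentials are $\zeta_i$ and $\zeta_i^{p-1}$. This gives a basis of $H^*(E;\cO)$. We label it by monomials in symbols $T_0,\dots,T_r$ of degree $2$ and exterior symbols $S_0,\dots,S_r$ of degree $1$. Let
\[
   \varepsilon:H^{2m}(E;\cO)\to\cO
\]
be the coefficient of $T_0^m$. It is the restriction to the subalgebra $\cO[\zeta_0]/(\zeta_0^p)$.

\begin{lem}\label{detect} Let $1\leq i\leq r$. For large $m$ there is a class $\gamma\in H^{2m}(E;\F)$ which vanishes in $H^{2m}(E;C^*(X))$ and satisfies $\varepsilon(\gamma)=a_i^{pm}$.
\end{lem}

\begin{proof} Pull back the standard generator along the projection $E\to\langle g_i\rangle$. Its image in $H^{2m}(E;C^*(X))$ comes from $H^{2m}(X_G)=0$. The projection sends $\zeta_0$ to $a_iz_i$. This ring map lifts to the periodic resolutions by the factors $1,a_i,a_i^p,a_i^{p+1},a_i^{2p},\dots$
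\end{proof}

Let $\cO^E$ be the algebra of functions $E\to\cO$, and let $Q_j\subset\cO^E$ be the submodule annihilated by $J^{pj+1}$. Then $Q_0=\cO$, and Lemma \ref{hopf} gives $Q_j\,Q_l\subset Q_{j+l}$.

\begin{lem}\label{test}
\begin{enumerate}[1)]
\item The image of $H^n(E;Q_j)\to H^n(E;Q_{j+1})$ is zero for odd $n$. For even $n$ it consists of the multiples of the image of $T_0^{n/2}$.
\item If $j\leq p-2$ and $\gamma\in H^{2m}(E;\cO)$ vanishes in $H^{2m}(E;Q_j)$, then $\varepsilon(\gamma)=0$.
\end{enumerate}
\end{lem}

\begin{proof} Use the basis of $\cO^E$ dual to the monomials in the $\zeta_i$, with the same weights. Then $H^*(E;Q_j)$ is computed by the part of weight at most $pj$ in a tensor product $C^{(0)}\otimes\dots\otimes C^{(r)}$. In each degree $n\geq0$ the complex $C^{(i)}$ has a basis $b_0,\dots,b_{p-1}$, and the weight of $b_l$ is $l$ times that of $\zeta_i$. This complex is the direct sum of
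\begin{itemize}
\item $\cO b_0$ in degree $0$,
\item two-term complexes $b_l\mapsto b_{l-1}$ starting in even degrees, and
\item two-term complexes $b_{p-1}\mapsto b_0$ starting in odd degrees.
\end{itemize}
Every two-term complex has a contraction raising weights by at most $p$, except for those of the last type in $C^{(0)}$.

Hence the tensor product splits, compatibly with weights, as $C'\oplus C''$, where $C''$ has a contraction raising weights by at most $p$. The summand $C'$ consists of $\cO$ in degree $0$ and, for each $m\geq1$, an element of degree $2m-1$ and weight $p(p-1)$ whose differential is $T_0^m$. The contraction of $C''$ gives 1). Projection to $C'$ gives 2).
\end{proof}

\section{Tame models for products of spheres}\label{tame}

We prove part 1) of Proposition \ref{later}. Put $W=\sum w_i$, so that $2W-1\leq p-2$.

A {\em tame algebra} is a sequence $B_0\to B_1\to\dots\to B_W$ of cochain complexes of $\F E$-modules, with a unit in $B_0$ and equivariant products $B_v\otimes B_w\to B_{v+w}$ for $v+w\leq W$. The products must be associative, graded commutative, and compatible with the maps of the sequence. We use the following form of the Cenkl--Porter theorem, see \cite{CP} and \cite[Section 3]{Ha}.

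\begin{thm} For $W<p$, the Cenkl--Porter forms on $X$ reduced modulo $p$ constitute a tame algebra $\cT$, natural in $X$. For $w\geq1$ the complex $\cT_w$ is connected to $C^*(X)$ by a natural zig-zag of quasi-isomorphisms. These are compatible with units, products and the maps $\cT_w\to\cT_{w+1}$.
\end{thm}

Let $\mathbf P$ be a free resolution of $\F$ over $\F E$, placed in degrees $\leq0$. Let $B$ be a tame algebra, let $w\geq1$, and let $\alpha:\mathbf P[-n-1]\to B_w$ be a chain map. Such a map represents a class in $H^{n+1}(E;B_w)$. We {\em attach a cell} $\bx=\mathbf P[-n]$ of degree $n$ and weight $w$ by forming the tame algebra with terms
\[
   \textstyle\bigoplus_j B_{v-jw}\otimes\Sym^j\bx
\]
and adding $\alpha$ to the differential of $\bx$. Extensions of a map $\psi:B\to B'$ over the cell correspond to null-homotopies of $\psi\alpha$. Only powers $j<p$ occur, and these are summands of tensor powers. Thus $\Sym^j\bx$ is quasi-isomorphic to $\Sym^j(\F[-n])$.

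\begin{lem}\label{model} There is a map of tame algebras $\phi:M\to\cT$ such that $M_W\to\cT_W$ is a quasi-isomorphism. The algebra $M$ arises from $\F$ by attaching, in order of increasing weight,
\begin{itemize}
\item a cell $\bx_i$ of degree $n_i$ and weight $w_i$ for each $i$, and
\item a cell $\by_i$ of degree $2n_i-1$ and weight $2w_i$ for each even $n_i$ with $2w_i\leq W$.
\end{itemize}
With $N_i=M_{w_i-1}+\bx_i$ and $N_i'=M_{2w_i-1}+\Sym^2\bx_i$, the following holds.
\begin{enumerate}[1)]
\item The attaching map of $\bx_i$ takes values in $M_{w_i-1}$, and its class restricts to zero on $E_0$.
\item There is a class $\hat x_i\in H^{n_i}(E_0;N_i)$ which projects to a generator of $H^{n_i}(E_0;\bx_i)=\F$. The attaching map of $\by_i$ takes values in $N_i'$, and its class restricts to $\hat x_i^2$ on $E_0$.
\end{enumerate}
\end{lem}

\begin{proof} Let $F_w\subset H^*(X)$ be spanned by the $x_I$ with $w_I\leq w$. We attach the cells by induction on their weight $w$, and show that $\phi$ maps $H^*(M_w)$ isomorphically onto $F_w$. We use the following fact repeatedly. If a complex $C$ has no cohomology below degree $n$ and $E$ acts trivially on $H^n(C)$, then
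\[
   H^n(E;C)\cong H^n(E_0;C)\cong H^n(C)\, .\tag{$*$}
\]

Let $w_i=w$. The cone $C$ of $M_{w-1}\to\cT_w$ has cohomology $H^*(X)/F_{w-1}$. By the first condition on the weights this vanishes below degree $n_i$. By $(*)$ the class $x_i$ lifts to $H^{n_i}(E;C)$. A representative of the lift consists of a chain map $\alpha$ into $M_{w-1}$ and a null-homotopy of $\phi\alpha$. We use these to attach $\bx_i$ and to extend $\phi$. Then $\phi$ identifies $H^*(N_i)$ with $F_{w-1}\oplus\F x_i$.

Since $E_0$ acts trivially on $\cT_w$, we have the class $1\otimes x_i\in H^{n_i}(E_0;\cT_w)$. By $(*)$ its image in $H^{n_i}(E_0;C)$ is the restriction of our lift. This proves 1). Applying $(*)$ to the cone of $N_i\to\cT_w$ shows that $1\otimes x_i$ comes from a class $\hat x_i\in H^{n_i}(E_0;N_i)$. It projects to a generator, because $x_i\notin F_{w-1}$.

Now let $n_i$ be even and $2w_i=w$. Let $y\in H^{2n_i}(N_i')$ be the class underlying $\hat x_i^2$. It projects to a generator of $H^*(\Sym^2\bx_i)$. So $H^*(N_i')=F_{w-1}\oplus\F y$, and $\phi(y)=x_i^2=0$. By the second condition on the weights, the lowest cohomology of the fibre of $N_i'\to\cT_w$ is $\F y$, in degree $2n_i$. Hence $(*)$ provides an attaching map for $\by_i$ and an extension of $\phi$. The restriction of the attaching class to $E_0$ and the class $\hat x_i^2$ both come from this fibre, and both have the underlying class $y$. By $(*)$ they agree, which proves 2).

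When all cells of weight $w$ have been attached, $M_w/M_{w-1}$ is the weight $w$ part of a tensor product with one factor for each $i$ with $w_i\leq w$. In weights at most $w$ this factor has the cohomology of
\[
   \Lambda(x_i)\, ,\qquad \F[x_i]\ \text{ with }2w_i>w\, ,\qquad\text{or}\qquad \big(\F[x_i]\otimes\Lambda(y_i),\ dy_i=x_i^2\big)\, .
\]
In each case it is spanned by $1$ and $x_i$. Thus $\dim H^*(M_w)\leq\dim F_w$. The image of $H^*(M_w)$ contains $F_w$ by multiplicativity. This completes the induction, and $F_W=H^*(X)$.
\end{proof}

Let $k'$ be the number of cells $\by_i$, and choose a variable $u_i$ for each of them. Start with $\cO=\F[[a,u]]$. Consider the tame algebra $Q'$ given by
\[
   Q'_0=Q_0\, ,\qquad Q'_w=Q_{2w-1}\quad(1\leq w\leq W)\, .
\]
We construct a map $\psi:M\to Q'$ one cell at a time, passing to quotients of $\cO$ along the way.

Put $\bar\cO=\cO/(a_1,\dots,a_r)$. Reduction modulo the $a_i$ and restriction of functions to $E_0$ map $Q_j$ to the kernel $\bar Q_j$ of $z_0^{j+1}$ on $\bar\cO^{E_0}$. Let $\bar\psi$ be the composite of $\psi$ with this map. For $j\leq p-2$ the $\bar\cO$-module $H^{2m}(E_0;\bar Q_j)$ is free on $t^m$. Here $t$ is the standard generator of $H^2(E_0)$, and $t^m$ is the restriction of $T_0^m$.

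Consider a cell of degree $n$ and weight $w$, with attaching map $\alpha$. Both $M_{w-1}$ and the products of two elements of positive weights with sum $w$ are mapped into $Q_{2w-2}$. By Lemma \ref{model}, $\psi\alpha$ therefore takes values in $Q_{2w-2}$. So Lemma \ref{test} describes its class in $H^{n+1}(E;Q'_w)$.

If $n$ is even, this class is zero and $\psi$ extends over the cell, which is some $\bx_i$. We may alter the extension by a cocycle representing any multiple of $T_0^{n_i/2}$. If the cell $\by_i$ exists, we use this freedom to arrange that
\[
   \bar\psi(\hat x_i)=u_i\,t^{n_i/2}\, .
\]

If $n$ is odd, the class equals $f\,T_0^{(n+1)/2}$ for some $f\in\cO$. We replace $\cO$ by $\cO/(f)$ and extend $\psi$. By Lemma \ref{model}, the image of $f$ in $\bar\cO$ is $0$ for a cell $\bx_i$ and $u_i^2$ for a cell $\by_i$. In particular $f$ lies in the maximal ideal.

Altogether we have imposed $k_o+k'$ equations, and we have a unital map of complexes $M_W\to Q_{2W-1}$. Since $M_W$ is quasi-isomorphic to $C^*(X)$ compatibly with units, the classes of Lemma \ref{detect} vanish in $H^*(E;Q_{2W-1})$. By Lemma \ref{test} each $a_i$ is nilpotent in the final ring $\cO$. As $u_i^2\in(a_1,\dots,a_r)$, so is each $u_i$. This proves part 1) of Proposition \ref{later}.

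\section{Filtered models for products of odd dimensional spheres}\label{odd}

We prove part 2) of Proposition \ref{later}. Section \ref{filt} is now applied to $G_0$, so $E=E_0\times G_0$ acts trivially on $H^*(X)$. We start with $\cO=\F[[a_1,\dots,a_{r_0}]]$. Whenever $\cO$ is replaced by a quotient, all earlier constructions are base changed. In this section algebras are $E_\infty$-algebras in the sense of \cite{Lu}, and attaching cells means forming a pushout along a map from a free algebra. The plan is to equip all of $C^*(X)$ with weights, in such a way that the powers of $T_0$ are too heavy to become coboundaries.

Put
\[
   c=p^2/2\, ,\qquad \rho_i=(p+1)w_i\, ,\qquad v_i=c(n_i-1)+\rho_i\in\Z\, .
\]
Since $2w_i\leq p-1$, we have $\rho_i<c$. Assign the weights $p^2$ and $p$ to $T_0$ and $S_0$, the weights $p$ and $1$ to $T_j$ and $S_j$ for $j\geq1$, and the weight $v_i$ to $x_i$.

\begin{lem}\label{count} Let $\mu$ be a monomial of degree $d$ of the form $T^\alpha S^\beta x_I$.
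\begin{enumerate}[1)]
\item The weight of $\mu$ is at most $cd$, with equality only for powers of $T_0$.
\item If $d=n_i$, the weight of $\mu$ is at most $v_i$.
\item If $d=n_i+1$, $n_I<n_i$ and $\mu$ is not a power of $T_0$, the weight of $\mu$ is at most $v_i$.
\end{enumerate}
\end{lem}

\begin{proof} Call $c\cdot\text{degree}-\text{weight}$ the defect. It is additive. For $j\geq1$, the defects of $T_0$, $T_j$, $S_0$, $S_j$, $x_l$ are $0$, $2c-p$, $c-p$, $c-1$, $c-\rho_l$. All but the first are positive, which gives 1).

In 2) there is a factor $S_j$, or a factor $x_l$ with $n_l\leq n_i$. So the defect is at least $c-\rho_i$.

In 3) there is a factor $T_j$ with $j\geq1$, or there are two distinct factors of odd degree. The defect is at least $2c-\rho_i$. Indeed $p+1\leq\rho_i$, we have $p+\rho_l\leq\rho_i$ for $n_l<n_i$, and we have $\rho_j+\rho_l\leq\rho_i$ for $n_j+n_l<n_i$.
\end{proof}

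Consider the Rees algebra
\[
   \mathcal H=\bigoplus_{w\in\Z}J^{-w}\tau^w=\cO[\tau][Z_0,\dots,Z_{r_0}]/(Z_i^p)\, ,\qquad Z_0=\zeta_0\tau^{-p}\, ,\quad Z_j=\zeta_j\tau^{-1}\, ,
\]
graded by the exponent of $\tau$. By Lemma \ref{hopf} it is a cocommutative bialgebra over $\cO[\tau]$. So the derived $\infty$-category $\cC$ of graded $\mathcal H$-modules is symmetric monoidal under the tensor product over $\cO[\tau]$. Setting $\tau=1$ defines a symmetric monoidal functor $Z\mapsto|Z|$ to the derived category of $\cO E$, which preserves colimits.

Let $\one(v)$ be the trivial module $\cO[\tau]$ with generator in weight $v$, and let $\one=\one(0)$. The periodic resolutions for the $Z_i$ show that $\Ext^*_\cC(\one(v),\one)\to H^*(E;\cO)$ is the inclusion of the span of the monomials of weight at most $v$. Let $\Phi^*_v(Z)$ be the cohomology of the cone of
\[
   \RHom_\cC(\one(v),Z)\to\RHom_{\cO E}(\cO,|Z|)\, .
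\]
These groups are the obstructions to lifting classes to weight $v$, and they form long exact sequences in $Z$. We have just seen that
\[
   \Phi_v^*\big(\one(v_I)[-n_I]\big)\ \text{ is free on the monomials }T^\alpha S^\beta x_I\text{ of weight }>v\, .
\]
We say that $Z$ has {\em type $s$} if it is a finite iterated extension of objects $\one(v_I)[-n_I]$ with $n_I\leq s$.

\begin{lem}\label{cells} Let $n$ be odd. Grade the trivial square zero algebra $\F\oplus\F[-n]$ by placing $\F[-n]$ in arity $1$. This algebra is obtained from $\F$ by attaching cells in order of increasing arity: one cell of arity $1$ and degree $n$, and cells of arities $j\geq p$ and degrees at most $j(n-1)+1$.
\end{lem}

\begin{proof} In arity $j$, attach the cells that make the map to the given algebra an equivalence in that arity. For $1<j<p$ none are needed, because the free algebra on a class of odd degree vanishes in these arities. The cells of arity $j$ form the arity $j$ part of the derived indecomposables. For a trivial algebra this part is $(\mathrm{Bar}(j)\otimes\F[-n]^{\otimes j})_{h\Sigma_j}$, where $\mathrm{Bar}$ is the bar construction of the commutative operad. The homology of $\mathrm{Bar}(j)$ is concentrated in homological degree $j-1$, see \cite{Fr}. This gives the bound on the degrees.
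\end{proof}

Apply this to each $n_i$. To a cell of arity $j$ belonging to $n_i$ we assign the {\em stage} $jn_i$ and the weight $jv_i$. Cells with $j\geq p$ are called {\em higher cells}. A higher cell of degree $d$, weight $v$ and stage $s$ satisfies $d+1<s$, because $j\geq3$. It also satisfies $c(d+1)<v$, because $j\rho_i>2c$. By Lemma \ref{count},
\[
   \Phi^d_v(Z)=\Phi^{d+1}_v(Z)=0\quad\text{for every $Z$ of any type.}\tag{$**$}
\]

Let $K^s$ be the tensor product over $i$ of the algebras formed by the cells of stage at most $s$. We regard it as an algebra in $\cC$ graded by stage, a cell of degree $d$ and weight $v$ being $\one(v)[-d]$. For $t\leq s$ its stage $t$ part is the sum of the $\one(v_I)[-n_I]$ with $n_I=t$.

Let $A$ be the algebra $C^*(X)\otimes\cO$, with the increasing multiplicative filtration by the truncations $A_t$ to degrees at most $t$. By induction on $s$ we construct
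\begin{itemize}
\item a filtered algebra $B^s$ in $\cC$, built from the cells of stage at most $s$, with $\gr B^s\simeq K^s$, and
\item a map of filtered algebras $\phi:|B^s|\to A$ such that $\gr\phi$ sends $x_i$ to $x_i$ for $n_i\leq s$.
\end{itemize}
It follows that, for $t\leq s$, the object $B^s_t$ has type $t$ and $\phi:|B^s_t|\to A_t$ is an equivalence. We begin with $B^0=\one$.

Suppose that $B=B^{s-1}$ has been constructed. A cell of stage $s$, degree $d$ and weight $v$ has an attaching map $\bar\alpha:\one(v)[-d-1]\to\gr_sB$. Choose a null-homotopy of its image in $\gr_sA=(H^s(X)\otimes\cO)[-s]$. For a higher cell this is possible because $d+1<s$. For the cell $x_i$ we have $\bar\alpha=0$, and we take the null-homotopy given by the invariant class $x_i$.

Since $|B_{s-1}|\simeq A_{s-1}$, the maps $|B_s|\to A_s$ and $|\gr_sB|\to\gr_sA$ have the same fibre. So we obtain a map $\alpha:\cO[-d-1]\to|B_s|$ over $|\bar\alpha|$, together with a null-homotopy of $\phi\alpha$. The obstruction to lifting $\alpha$ to $\cC$ compatibly with $\bar\alpha$ lies in $\Phi^{d+1}_v(B_{s-1})$. If all these obstructions vanish, we attach the cells along the lifts and extend $\phi$ by the null-homotopies. The result has the required properties, because $\gr$ and $|\cdot|$ preserve free algebras and pushouts.

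For higher cells the obstructions vanish by $(**)$. Now let $n_i=s$, and put $v=v_i$, which depends only on $s$. By Lemma \ref{count} the groups $\Phi_v^s$ and $\Phi^{s+1}_v$ vanish on the cofibre of the unit $\one\to B_{s-1}$, and
\[
   \Phi_v^{s+1}(B_{s-1})\cong\Phi_v^{s+1}(\one)=\cO\cdot T_0^{(s+1)/2}\, .
\]
Let $\kappa$ be the connecting map of $A_{s-1}\to A_s\to\gr_sA$, and consider the $\F$-linear map
\[
   f:H^s(X)\xrightarrow{\ \kappa\ }H^{s+1}(E;A_{s-1})\longrightarrow\Phi_v^{s+1}(B_{s-1})\cong\cO\, .
\]
Up to sign, the obstruction for the cell $x_i$ is $f(x_i)$.

\begin{lem} The map $f$ takes values in the maximal ideal, vanishes on decomposable classes, and is invariant under $G$.
\end{lem}

\begin{proof} Modulo the maximal ideal all $a_j$ vanish, and $Z_0$ generates the Rees algebra of $E_0$. Restriction to this subalgebra preserves the coefficient of $T_0^{(s+1)/2}$. The class $\kappa(x)$ restricts to zero on $E_0$, because $E_0$ acts trivially on $X$. This proves the first claim.

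A decomposable monomial $x_I$ of degree $s$ defines a map $\one(v_I)[-s]\to\gr_sB$, and $v_I\leq v$ by Lemma \ref{count}. The connecting map of $B$ therefore lifts $\kappa(x_I)$ to weight $v$. So $f(x_I)=0$.

An element $g\in G$ acts on the filtered algebra $A$ and commutes with $E$. The cells of $B$ have stage less than $s$, and $\phi$ is an equivalence in these stages. Hence $g$ is covered by an endomorphism of $|B|$. We lift it to an endomorphism of $B$, one cell at a time. For a cell of degree $d$, weight $v'$ and stage $t$, the obstruction lies in $\Phi^d_{v'}(B_t)$. This group vanishes by part 2) of Lemma \ref{count} or by $(**)$. The lift preserves the unit, so it acts as the identity on $\Phi_v^{s+1}(B_{s-1})$. Since $\kappa$ commutes with $g$, we get $f(gx)=f(x)$.
\end{proof}

Thus $f$ factors through the degree $s$ part of $(V\otimes\F)_G$. We divide $\cO$ by the values of $f$ on a basis of this space. Then all obstructions vanish and $B^s$ exists.

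At $s=\dim X$ we have imposed $\dim(V\otimes\F)_G$ equations. We have also found an object $Z=B^s_s$ with $|Z|\simeq C^*(X)\otimes\cO$, such that the cofibre of the unit $\one\to Z$ has type $s$. Let $m\geq1$ and $v=p^2m-1$. By part 1) of Lemma \ref{count}, $\Phi^{2m-1}_v$ vanishes on this cofibre. Therefore
\[
   \cO\cdot T_0^m=\Phi^{2m}_v(\one)\to\Phi_v^{2m}(Z)
\]
is injective. In other words, $\varepsilon$ vanishes on the kernel of $H^{2m}(E;\cO)\to H^{2m}(E;|Z|)$. By Lemma \ref{detect} every $a_i$ is nilpotent in the final ring $\cO$. This proves part 2) of Proposition \ref{later}.

\section{Free loop spaces and Morava $E$-theory}\label{loops}

In this section $p$ is any prime. We first deduce Theorem \ref{high} from Theorem \ref{growth}. Suppose that $(\Z/p)^{k+1}$ acts freely on $X$. Since $2+2(1+p+\dots+p^k)\leq4p^k$, Theorem \ref{growth} applies with $r=k+1$ and $q=\min n_i$. But the Betti numbers of $\Omega S^n$ are at most $1$ for $n\geq2$. So $\sum_{j\leq N}\dim H^j(\Omega X;\F_p)\leq(N+1)^k$, which is a contradiction.

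We turn to Theorem \ref{growth}. Put $b(N)=\sum_{j\leq N}\dim H^j(\Omega Y;\F_p)$. We may assume that these numbers are finite and that $r\geq1$. The group $\Gamma=G\times S^1$ acts on the free loop space $LY$. Let $\cL$ be a CW model of the Borel space $(LY)_\Gamma$, with skeleta $\cL^{(N)}$. Its fundamental group is $G$.

There are fibrations $(LY)_G\to\cL\to BS^1$ and $\Omega Y\to(LY)_G\to Y_G$. Every finite $\F_pG$-module is an iterated extension of trivial ones. Hence the two Serre spectral sequences give
\begin{equation}\label{betti}
   \sum_{j\leq N}\dim H^j(\cL;\F_p)\leq\dim H^*(Y_G;\F_p)\cdot(N+1)\,b(N)\, .
\end{equation}

Let $\E$ be a Morava $E$-theory of height $r$ with finite residue field. It is a commutative ring spectrum \cite{GH}, and $\E^0$ is a complete regular local ring. We recall the following facts from \cite[Sections 5 and 6]{HKR} and \cite[\S4]{Dr}.
\begin{itemize}
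\item The ring $R=\E^0(BG)=\E^0[[t_1,\dots,t_r]]/([p](t_1),\dots,[p](t_r))$ is finite and free over $\E^0$, and $R[1/p]$ is \'etale over $\E^0[1/p]$. Moreover $\E^0(B\Gamma)=R[[u]]$.
\item Drinfeld's ring of level structures $D=R/\mathfrak q$ is finite and flat over $\E^0$. It is a regular local ring with regular parameters $t_1,\dots,t_r$.
\item Over $D$, the series $[p](x)$ is a unit multiple of $\prod_{v\in\F_p^r}(x-t_v)$, where $t_v$ is the formal sum of the $[v_i](t_i)$.
\end{itemize}
In particular the localization $R_{\mathfrak q}$ is a field.

For $F\in R[[u]]$ let $\ord F$ be the order of its image in the regular local ring $D[[u]]$. This function is additive on products. Each $t_v$ with $v\neq0$ has order $1$, so $\ord p=p^r-1$. Put
\[
   \chi_n=\prod_{j=1}^n[j](u)\, ,\qquad\theta=1+\frac{p^r-1}{p-1}\, .
\]
The lowest term of $\chi_n$ as a series in $u$ is $n!\,u^n$. Therefore $\ord\chi_n\leq\theta n$. Our hypothesis says that $q>2\theta$.

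\begin{lem}\label{skeleton} There is a constant $m_0$ such that $\ord F\geq N/2-m_0$ for every $F\in R[[u]]$ which vanishes on the $N$-skeleton of $B\Gamma$.
\end{lem}

\begin{proof} The $E_2$-term of the Atiyah--Hirzebruch spectral sequence of $B\Gamma$ is a finitely generated module over the Noetherian ring $\E^*[t_1,\dots,t_r,u]$, which acts through permanent cycles. So the associated graded module of $R[[u]]$ for the skeleton filtration is finitely generated over $\E^0[t_1,\dots,t_r,u]$. Let $F_1,\dots,F_l$ represent generators, of filtration at most $2m_0$. The filtration is Hausdorff, because the $\E$-cohomology groups of the finite skeleta are compact. By successive approximation $F=\sum h_iF_i$, where the $h_i$ are power series in the $t_j$ and $u$ without terms of degree less than $N/2-m_0$.
\end{proof}

The geometric input is the following lemma, which is proved in the appendix.

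\begin{lem}[Loop lemma]\label{loop} Let $N<(n+1)q$. If $F\in\E^0(B\Gamma)$ vanishes on $\cL^{(N)}$, then $\chi_nF$ vanishes on the $N$-skeleton of $B\Gamma$.
\end{lem}

In order to count, we need a theory with finite coefficients which still sees $D$. Let $\mathcal R$ be the function spectrum $\E^{BG}$, and let $\varphi_1,\dots,\varphi_l$ generate $\mathfrak q$. Let $\mathcal K$ be the tensor product over $\mathcal R$ of the fibres of the maps $\varphi_j:\mathcal R\to\mathcal R$. It comes with a map $\mathcal K\to\mathcal R$. This map has a section after localization at $\mathfrak q$, since there all $\varphi_j$ vanish. Hence there is a class $\xi\in\pi_0\mathcal K$ whose image $\bar\xi\in R$ does not lie in $\mathfrak q$.

For spaces $Z$ over $BG$ put
\[
   h^*(Z)=\pi_{-*}(\mathcal K\otimes_{\mathcal R}\E^Z)\, .
\]
This is a cohomology theory on spaces over $BG$. It is a module over $\E^*(Z)$ and maps naturally to $\E^*(Z)$.

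Since $D/(t_1,\dots,t_r)$ is the residue field, the restrictions of the $\varphi_j$ to a point generate the maximal ideal of $\E^0$. The groups $h^j(\mathrm{pt})$ are finitely generated over $\E^0$ and are killed by the squares of these restrictions. So they are finite $p$-groups, and by periodicity their orders are bounded.

Consider the ideal
\[
   I_N=\{F\in R[[u]]\ |\ F\xi=0\text{ in }h^0(\cL^{(N)})\}\, .
\]
The quotient $R[[u]]/I_N$ embeds in the image of $h^0(\cL^{(N+1)})\to h^0(\cL^{(N)})$. By the Atiyah--Hirzebruch spectral sequence with local coefficients, this image is an iterated extension of subquotients of the groups $H^j(\cL;h^{-j}(\mathrm{pt}))$ for $j\leq N$. The coefficients are iterated extensions of a bounded number of trivial modules $\F_p$. By \eqref{betti} there is thus a constant $C$ with
\begin{equation}\label{upper}
   \log_p\big|R[[u]]/I_N\big|\leq C\,(N+1)\,b(N)\, .
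\end{equation}

On the other hand, let $F\in I_N$. Then $F\bar\xi$ vanishes on $\cL^{(N)}$. Lemma \ref{loop} with $n=\lfloor N/q\rfloor$ and Lemma \ref{skeleton} give
\[
   \ord F\ \geq\ \Big(\frac12-\frac\theta q\Big)N-m_0-\ord\bar\xi\, .
\]
As $q>2\theta$, there is an $\epsilon>0$ such that the right hand side is at least $\epsilon N$ for large $N$. So $R[[u]]/I_N$ maps onto the quotient of $D[[u]]$ by the $\lceil\epsilon N\rceil$-th power of its maximal ideal. Since $D[[u]]$ is regular of dimension $r+1$, this quotient has length at least $(\epsilon N)^{r+1}/(r+1)!$. Comparison with \eqref{upper} proves Theorem \ref{growth}.

\section{Appendix: Proof of the loop lemma}

Choose a closed smooth manifold $\mathcal B$ with an $(N+1)$-connected map to $B\Gamma$, for instance a product of lens spaces and a complex projective space. Let $d=\dim\mathcal B$, and let $B\subset\mathcal B$ be the $N$-skeleton of a smooth triangulation. It suffices to show that $\chi_nF$ vanishes on $B$.

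Let $\tilde P\to\mathcal B$ be the induced principal $\Gamma$-bundle, and let $\pi:P=\tilde P/G\to\mathcal B$ be the associated circle bundle. Over a subset $U\subset\mathcal B$, a $\Gamma$-map from $\tilde P$ to $LY$ is the same as a $G$-map from $\tilde P$ to $Y$. Hence a section of $\tilde P\times_GY\to P$ over $\pi^{-1}(U)$ yields a lift of $U\to B\Gamma$ to $\cL$.

Triangulate $P$ smoothly, and let $\Sigma\subset P$ be the dual skeleton of dimension $d-q$. Its complement deformation retracts onto the $q$-skeleton. As $Y$ is $(q-1)$-connected, there is a section over $P\setminus\Sigma$. The same holds after $\Sigma$ is moved by a diffeomorphism of $P$.

We claim that, after such a move, each fibre of $\pi$ over $B$ meets $\Sigma$ in at most $n$ points. Fix open simplices $\sigma_0,\dots,\sigma_n$ of $\Sigma$ and $\sigma$ of $B$. The conditions
\[
   x_i\in\sigma_i\, ,\qquad\pi(y_0)=\dots=\pi(y_n)\in\sigma
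\]
on points $(x_i,y_i)_{0\leq i\leq n}$ define a submanifold of $(P\times P)^{n+1}$ of codimension at least
\[
   (n+1)(q+1)+(n+1)d-N>(n+1)\dim P\, .
\]
By multijet transversality \cite[Theorem II.4.13]{GG}, for a generic smooth map $\psi:P\to P$ no tuple $(x_i,\psi(x_i))$ with distinct $x_i$ lies in one of these finitely many submanifolds. Diffeomorphisms form an open set of maps, so we may take $\psi$ to be one. Replacing $\Sigma$ by $\psi(\Sigma)$ proves the claim.

Let $U_1=B\setminus\pi(\Sigma)$. This is an open subset of $B$ which lifts to $\cL$. It is a polyhedron of dimension at most $N$, so the lift is homotopic to a map into $\cL^{(N)}$. Therefore $F$ vanishes on $U_1$.

Let $\mathcal V\to B$ be the vector bundle whose fibre at $b$ consists of the real trigonometric polynomials on the circle $\pi^{-1}(b)$ of degree at most $n$ and with mean zero. It is the sum of the first $n$ powers of the complex line bundle associated to $P$. Its Euler class is thus $\chi_n$.

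Let $z_1,\dots,z_m$, with $m\leq n$, be the points of $\Sigma$ in $\pi^{-1}(b)$, which we identify with the unit circle. For a suitable constant $\lambda$ the function
\[
   1-\lambda\prod_{i=1}^m|z-z_i|^2
\]
lies in $\mathcal V_b$, and it equals $1$ at each $z_i$. Since $\Sigma$ is compact, a local section of $\mathcal V$ through this element is positive on $\Sigma$ in all nearby fibres. A partition of unity gives a section of $\mathcal V$ which is positive on $\Sigma\cap\pi^{-1}(B)$. This section has no zeros on some open neighbourhood $U_2$ of $B\cap\pi(\Sigma)$, so $\chi_n$ vanishes on $U_2$.

As $B=U_1\cup U_2$, the product $\chi_nF$ vanishes on $B$. This completes the proof of Lemma \ref{loop}.

\end{document}
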